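\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\st}{\mathsf t}
\newcommand{\se}{\mathsf e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\tv}{\tilde v}
\newcommand{\bn}{\bar\nu}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Non-cutoff Boltzmann equation with anharmonic potentials]{Nonlinear stability and optimal decay exponent for the non-cutoff Boltzmann equation with radial anharmonic confining potentials}
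\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Boltzmann equation without angular cutoff in the potentials $|x|^p/p$, $p>2$, and $\jb x^p/p$, $1<p<2$. We prove that every equilibrium $M$, rotating or not, is nonlinearly asymptotically stable. Data that have the conserved moments of $M$ and satisfy $|F_0-M|\le\eps M^{\lambda_1}$, with $\lambda_1\le1$ close to $1$, launch global weak solutions with
$|F-M|\ls\eps\jb t^{-(\lambda_1-\lambda_2)(p+2)/2+\delta}M^{\lambda_2}$.
This exponent was obtained by He, Ji and Li for the linearized equation. We show that it cannot be improved. The kernels covered include all inverse power laws. The proof uses a barrier that depends on the collision time of each Hamiltonian orbit. For rotating equilibria it also uses grazing collisions to move particles off resonant orbits.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
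\tableofcontents

\section{Introduction}
In a trapped gas the collision rate is proportional to the local density, which is exponentially small far from the center. Particles on large orbits therefore relax very slowly. He, Ji and Li \cite{HJL} quantified this effect for the linearized Boltzmann equation in radial anharmonic potentials. They left open the nonlinear problem and the sharpness of their rate. We address both questions for kernels without angular cutoff.

\subsection{The Boltzmann equation}
For $x,v\in\R^3$ we study
\begin{equation}\label{B}
(\pa_t+\T)F=Q(F,F),\qquad \T=v\cdot\na_x-\na_x\Phi\cdot\na_v,
\end{equation}
where $\Phi=|x|^p/p$ with $p>2$, or $\Phi=\jb x^p/p$ with $1<p<2$. Here
\[
Q(F,G)=\int_{\R^3\times\mathbb S^2}B\,[F(v_*')G(v')-F(v_*)G(v)]\,d\sigma dv_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
Let $\theta$ be the angle between $\sigma$ and $v-v_*$. We assume:
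\begin{itemize}
\item[(A1)] $B=|v-v_*|^\gamma b(\cos\theta)$ with $-3<\gamma\le1$;
\item[(A2)] $b\sim\theta^{-2-2s}$ for $0<\theta\le\pi/2$ and $b=0$ otherwise, with $0<s<1$;
\item[(A3)] $\gamma+2s\le2$.
\end{itemize}
Inverse power laws satisfy $\gamma+4s=1$, and hence (A3).

\subsection{Equilibria and the linear theory}
Put $E=\Phi+|v|^2/2$ and $\ell=x\times v$. The integrals of $F$ against $1,E,\ell$ are conserved. By \cite[Theorem 1.4 and Section 2]{HJL}, the equilibria of finite mass and energy are
\begin{equation}\label{eq}
M=A_0\exp(-\beta_0E+\omega\cdot\ell),\qquad A_0,\beta_0>0,\quad\omega\in\R^3,\quad\omega=0\text{ if }p<2.
\end{equation}
The main stability theorem of \cite{HJL} concerns solutions of the equation linearized at $M$ whose five moments vanish. For $1/2<\lambda_2<\lambda_1<1$ and $\delta>0$ it gives
\begin{equation}\label{lin}
\|M^{-\lambda_2}f(t)\|_{L^2}\ls\jb t^{-(\lambda_1-\lambda_2)(p+2)/2+\delta}\|M^{-\lambda_1}f(0)\|_{L^2}.
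\end{equation}

\subsection{Related works}\leavevmode

$\bullet$ Without a force, the non-cutoff theory near a Maxwellian goes back to \cite{GS,AMUXY}. Data that are small only in a weighted $L^\infty$ norm are treated in \cite{AMSY,SS}. Large potentials on a torus are treated, with cutoff, in \cite{Kim}.

$\bullet$ With confinement in $\R^3$, the undamped modes of linear models with uniform collision strength are classified in \cite{CDHMMS}. The closest nonlinear results concern the harmonic potential. Cao, He and Ji \cite{CHJ} treat the Landau equation in Sobolev spaces. He and Ji \cite{HJ} treat the cutoff Boltzmann equation in weighted $L^\infty$ spaces, with a decay exponent less than $1$. We know of no nonlinear stability result for the non-cutoff Boltzmann equation in a confining potential on $\R^3$.

$\bullet$ Several of our tools are borrowed. The orbit average of the collision frequency and the slowly decreasing Gaussian index are used in \cite{HJ}; the latter goes back to \cite{DYZ}. The virial $x\cdot v$ is used as in \cite{HJL}. Barriers for the Boltzmann equation were developed in \cite{GPV,Sil,IMS}. The gain of integrability through Kolmogorov's kernel follows \cite{PP,GIMV,IS}. Strong compactness due to the angular singularity follows \cite{Lions,AV}. Contradiction arguments based on the classification of Maxwellian solutions appear in \cite{Guo}.

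\subsection{Main difficulties and contributions}\leavevmode

\underline{(1). A barrier adapted to orbits.}
Far from the center the perturbation is much larger than $M$, so the linear dissipation does not dominate the quadratic term. Duhamel's formula loses derivatives, since the equation is quasilinear. We construct a supersolution instead. It decays on orbits whose collision time has already elapsed, and it is essentially frozen on the others. Collisions mix these two classes. For the weight $M^{1-m}$ with $m$ small, the resulting error is of order $m$, whereas long jumps produce a damping of order $m^s$. This is what closes the estimate.

\underline{(2). Resonances.}
When $\omega\ne0$, the equilibrium density is not radial. The collision time of an orbit then depends on the precession of its apsides, and averaging fails on resonant orbits. We add to the barrier a bounded function with regularized cusps at the resonances. Grazing collisions acting on the cusps pay for this failure.

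\underline{(3). The exponent.}
We recover the exponent in \eqref{lin} for the nonlinear equation and prove a matching lower bound.

\subsection{Notation}
We write $f\ls g$ for $f\le Cg$, and $f\sim g$ if also $g\ls f$. The symbol $e^{o(\Phi)}$ stands for a quantity bounded by $C_\delta e^{\delta\Phi}$ for every $\delta>0$. An \emph{invariant} is a function annihilated by $\T$. Cutoff functions are smooth and take values in $[0,1]$. Throughout,
\[
a=\frac2{p+2}\in\Big(0,\frac23\Big).
\]

\subsection{Main results}
We use \emph{suitable} solutions. These are nonnegative weak solutions that have some Gaussian upper bound on each finite time interval and satisfy a local energy inequality; see Definition \ref{suit}. Classical solutions with a Gaussian upper bound are suitable.

\begin{theorem}[Nonlinear stability]\label{main}
Assume {\rm(A1)--(A3)} and let $M$ be any equilibrium \eqref{eq}. There is $\lambda_0\in(2/3,1)$ with the following property. For
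\[
\lambda_0<\lambda_1\le1,\qquad0\le\lambda_2<3\lambda_1-2,\qquad\delta>0,
\]
there are $\eps_0,C>0$ such that, if $0<\eps\le\eps_0$ and
\begin{equation}\label{data}
F_0\ge0,\qquad|F_0-M|\le\eps M^{\lambda_1},\qquad\int(1,E,\ell)(F_0-M)\,dxdv=0,
\end{equation}
then \eqref{B} has a global suitable solution with datum $F_0$. Every suitable solution with this datum satisfies
\begin{equation}\label{decay}
|F(t)-M|\le C\eps\,\jb t^{-(\lambda_1-\lambda_2)\frac{p+2}2+\delta}M^{\lambda_2}.
\end{equation}
\end{theorem}

\begin{theorem}[Optimality]\label{opt}
Let $\lambda_0<\lambda_1\le1$. For every small $\eps>0$ there is $F_0$ satisfying \eqref{data} such that, for every global suitable solution, every $\lambda_2\in[0,\lambda_1)$ and every $\mathsf q\in[1,\infty]$,
\[
\liminf_{t\to\infty}\frac{\log\|M^{-\lambda_2}(F(t)-M)\|_{L^{\mathsf q}}}{\log t}\ge-(\lambda_1-\lambda_2)\frac{p+2}2 .
\]
\end{theorem}

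\begin{remark}
A slight increase of $\lambda_2$ turns \eqref{decay} into the same bound in every $L^{\mathsf q}$. For data with $|F_0-M|\le\eps M$, the optimal decay exponent of $\|F(t)-M\|_{L^{\mathsf q}}$ is thus $(p+2)/2$. No regularity or strict positivity of $F_0$ is needed.
\end{remark}

\begin{remark}
We do not prove uniqueness or smoothness of the solutions. We do not determine the best $\lambda_0$; the linear estimate \eqref{lin} allows all $\lambda_1>1/2$ and does not need {\rm(A3)}. The constants $\eps_0$ and $C$ come from a compactness argument. Our proofs do not use \eqref{lin}.
\end{remark}

\subsection{Strategy and organization}
Section 2 contains the collision estimates, a comparison principle and local existence. Section 3 averages the collision frequency along orbits. Section 4 constructs the barriers, which bound the solution by its size on a fixed compact set, called the core. Section 5 controls the core by a Liouville theorem and a De Giorgi lemma, and proves Theorem \ref{main}. Section 6 proves Theorem \ref{opt}.

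\section{Collision estimates and suitable solutions}

\subsection{Normalization}
We rescale $t,v,F$, add a constant to $\Phi$, and multiply $b$ by a constant. This reduces the problem to
\[
M=e^{-H},\quad H=E-\omega\cdot\ell=\widetilde\Phi+\tfrac12|\tv|^2,\quad\tv=v-\omega\times x,\quad\widetilde\Phi=\Phi-\tfrac12|\omega\times x|^2,
\]
with $\Phi=V(|x|^2)$ and $V(u)=V_0+c_0(\iota+u)^{p/2}$. Here $\iota=0$ if $p>2$, $\iota=1$ if $p<2$, and $V_0$ is at our disposal. Set
\[
\mu(v)=e^{-|v|^2/2},\qquad\rho=e^{-\widetilde\Phi},\qquad\nu=\rho\jb\tv^{\gamma+2s}.
\]
Fix $\eta\in(0,1/100]$ with $\frac32(1+\frac\eta2)a\le1-6\eta$. Take
\[
a_-=(1-\tfrac\eta2)a<a_1<a_2<a<a_+\le(1+\tfrac\eta2)a,\qquad\tau_\pm=e^{a_\pm H}.
\]
Only $a_+$ will be adjusted later. Since $\omega=0$ unless $p>2$, we have $H/E\to1$ and $\widetilde\Phi/\Phi\to1$ at infinity. We choose $V_0$ so large that, everywhere, $\widetilde\Phi\ge\Phi/2\ge1$, $H\sim E$, $(1-a_2)H\ge10$, and $a_2H+1\le a_3E$ for some $a_3<a$.

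\subsection{The collision operator}
Fix $x$. The velocities $v_*$ and $n:=v_*'$ will be measured from $\omega\times x$. Put $h=v'-v$, so that $v_*=n+h$ and $h\perp n-\tv$. We write $f_h,f_n,f_*$ for the values of $f$ at the velocities $v',v_*',v_*$. In Carleman's variables,
\begin{equation}\label{J}
d\mathfrak m:=B\,d\sigma dv_*=J\,dh\,dn,\qquad J\sim|n-\tv|^{\gamma+2s}|h|^{-2-2s}\one_{|h|\le|n-\tv|}.
\end{equation}
Here $dh$ is the area measure on $(n-\tv)^\perp$, and $J=4B/(|\tv-v_*||n-\tv|)$ depends only on $|h|$ and $|n-\tv|$. Integrals in $h$ are principal values. Conservation of energy reads
\begin{equation}\label{en}
H_h-H=H_*-H_n=\tfrac12(|v_*|^2-|n|^2).
\end{equation}
The cancellation lemma \cite[Lemma 1]{ADVW} states that $S_F:=\int(F_n-F_*)\dm=F*_vS$, where
\begin{equation}\label{canc}
S(\xi)=2\pi\int_0^{\pi/2}\Big[\cos^{-3}\tfrac\theta2\,B\big(|\xi|/\cos\tfrac\theta2,\theta\big)-B(|\xi|,\theta)\Big]\sin\theta\,d\theta=C_b|\xi|^\gamma .
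\end{equation}
Hence $Q(F,G)=\int F_n(G_h-G)\dm+S_FG$. For $f\ge0$ we define
\[
\cN(f,G)=\int f_n\Big|\int(G_h-G)J\,dh+S(n-\tv)G\Big|\,dn,\qquad\text{so that}\quad|Q(g,G)|\le\cN(|g|,G).
\]
The linear operator for which we seek supersolutions is
\[
\cP W=(\pa_t+\T)W-Q(M,W)-\cN(W,M).
\]
For $c>0$ and $R\ge1$, (A1)--(A2) give
\begin{gather}
\int e^{-c|n|^2}\big(|n-\tv|^\gamma+|n-\tv|^{\gamma+2s}\big)dn+\int_{|h|>1}e^{-c|v_*|^2}\dm\ls\jb\tv^{\gamma+2s},\label{up}\\
\mathfrak m\{|v_*|\le1,\ |h|\ge R\}\gs R^{-2s}|\tv|^{\gamma+2s}\quad\text{if }|\tv|\ge10R.\label{low}
\end{gather}

A \emph{short segment} is a path $z\mapsto v+zh$ with $|z|\le1$, $|h|\le1$ and $h\perp n-\tv$. Along it, $|\pa_zH|\le2\jb n|h|$ and $\pa_z^2H=|h|^2$. Since $J$ is even in $h$, Taylor's formula yields
\begin{equation}\label{tay}
\Gamma(n,0)=0,\quad|\pa_z^2\Gamma(n,zh)|\le Ke^{-c|n|^2}|h|^2\quad\Longrightarrow\quad\Big|\int_{|h|\le1}\Gamma\dm\Big|\ls K\jb\tv^{\gamma+2s}.
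\end{equation}
A \emph{test barrier} is a bounded function $W\in C^1_{t,x,v}$ with $\na_v^2W$ continuous. It is \emph{admissible} if $0<W\ls M^\lambda$ for some $\lambda>0$ and, on short segments,
\[
|\pa_z^iW(v+zh)|\le e^{o(\Phi)+C|n|}|h|^iW(v),\qquad i=0,1,2.
\]

\begin{lemma}\label{coll}
{\rm(a)} If $0\le f\le M^\lambda$ with $\lambda>0$, and $W$ is admissible, then
\[
\cN(f,W)\le e^{o(\Phi)}\rho^{\lambda-1}\nu W+\int_{|h|>1}f_nW_h\dm .
\]
If also $W\le M^{\lambda'}$ with $\lambda'>0$, then
\[
\cN(f,W)\le e^{o(\Phi)}\rho^{\max(\lambda,\lambda')-1}\nu M^{\min(\lambda,\lambda')}\ls HM^{\min(\lambda,\lambda')}.
\]
{\rm(b)} If $f=Me^{\psi(H)}$ with $0<m_-\le\psi'\le m_+<1$, then $\cN(f,M)\le Ce^{-c|\tv|^2}\rho f$, where $c,C$ depend on $m_\pm$.
\end{lemma}
\begin{proof}
(a) Remove the term $W_h\one_{|h|>1}$ from the expression inside the absolute value in $\cN$. What remains is at most
$e^{o(\Phi)+C|n|}(|n-\tv|^\gamma+|n-\tv|^{\gamma+2s})W$.
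Now use $f_n\le\rho^\lambda\mu(n)^\lambda$ and \eqref{up}. For the second assertion, \eqref{en} gives $f_nW_h\le\rho^{\lambda+\lambda'}(\mu(\tv)\mu(v_*))^{\min(\lambda,\lambda')}$. The last inequality uses (A3).

(b) For $W=M$ the factor $e^{o(\Phi)}$ is absent. We have
\[
f_nM=f\rho\mu(n)e^{\psi_n-\psi},\qquad f_nM_h=f\rho\mu(v_*)e^{\psi_n-\psi}.
\]
The difference $\psi_n-\psi$ is at most $\frac12(m_+|n|^2-m_-|\tv|^2)$. By \eqref{en}, it is also at most $\frac12(m_+|v_*|^2-m_-|\tv+h|^2)$. Finally, $|h|\le|n-\tv|$ implies $|\tv|\le2|\tv+h|+|v_*|$. Conclude by \eqref{up}.
\end{proof}

\subsection{Suitable solutions}
The weak form of $Q$ is $\int Q(F,G)\varphi\,dv=\int GQ_F^*\varphi\,dv$. By Taylor's formula, for $\max(1,2s)<\mathsf h\le2$,
\begin{equation}\label{dual}
Q_F^*\varphi=\int F_*(\varphi_h-\varphi)\dm,\qquad|Q_F^*\varphi|\ls\|\varphi\|_{C_v^{\mathsf h}}\,F*_v\big(|\cdot|^\gamma+|\cdot|^{\gamma+2s}\big).
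\end{equation}

\begin{definition}\label{suit}
A weakly continuous distributional solution of \eqref{B} on $[0,T]$ is \emph{suitable} if $0\le F\le CM^\lambda$ for some $C,\lambda>0$, and if the following holds. For every test barrier $W$, with $f=F-W$, and for $\beta(f)=f_+^2$ and $\beta(f)=f_-^2$,
\begin{multline}\label{LEI}
(\pa_t+\T)\beta(f)+\int F_n\big[\beta(f_h)-\beta(f)-\beta'(f)(f_h-f)\big]\dm\\
\le Q(F,\beta(f))+S_F\beta(f)+\beta'(f)\big[Q(F,W)-(\pa_t+\T)W\big]
\end{multline}
in distributions on $[0,T)\times\R^6$, with the initial value given by $F_0$. A global solution is suitable if it is suitable on every $[0,T]$.
\end{definition}

The name is taken from \cite{CKN}. For classical solutions \eqref{LEI} is an identity. The bracket on its left side is at least $((f_h)_\pm-f_\pm)^2$. The Gaussian bound justifies testing the equation with $1,E,\ell$, so these moments are conserved. From now on $g=F-M$.

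\begin{lemma}[Comparison]\label{comp}
Let $F$ be suitable on $[0,T]$ and let $W$ be admissible, with $|g(0)|\le W(0)$. Suppose that $\cP W\ge\cN(\min(|g|,W),W)$ a.e.\ on $\{|g|>W\}$. Then $|g|\le W$.
\end{lemma}
\begin{proof}
Take $\lambda\in(0,1]$ with $F+W\ls M^\lambda$, and suppose the claim holds up to time $t_0$. Let $\Gamma=M^{\lambda-K(t-t_0)}$, and consider only times $t\le\min(T,t_0+\lambda/2K)$. Let $\mathsf s<\infty$ be the essential supremum of $(|g|-W)_+/\Gamma$, and put $\widetilde W=W+\mathsf s\Gamma/2$.

On $\{|g|>\widetilde W\}$ we have $t>t_0$. Since $|g|\le\min(|g|,W)+\mathsf s\Gamma$ at all velocities, on this set
\[
(\pa_t+\T)\widetilde W-Q(F,\widetilde W)-|Q(g,M)|\ge\tfrac{\mathsf s}2\big(KH\Gamma-\cN(F,\Gamma)\big)-\mathsf s\cN(\Gamma,M)-\mathsf s\cN(\Gamma,W).
\]
By Lemma \ref{coll}(a), the right side is nonnegative for a large $K$ independent of $t_0$. Thus the last term of \eqref{LEI} is nonpositive for the barrier $M+\widetilde W$ with $\beta=f_+^2$, and for $M-\widetilde W$ with $\beta=f_-^2$.

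Test with cutoff functions of $H$ that increase to $1$, and use $S_F\ls H^{1/2}$. The quantity $I(t)=\int(|g|-\widetilde W)_+^2$ then satisfies $I(t)\le C\int_0^t(RI+e^{-cR^2})$ for every $R\ge1$. Gronwall's lemma and $R\to\infty$ give $I=0$. Hence $\mathsf s\le\mathsf s/2$, so $\mathsf s=0$. Finitely many such steps reach $T$.
\end{proof}

We shall use two compactness results.
\begin{itemize}
\item[(C1)] \cite{DL} Suppose $f^i$ is bounded in $L^2_{\rm loc}$ and $(\pa_t+v\cdot\na_x)f^i$ is locally bounded in $L^2_{t,x}H_v^{-4}$. Then $\int f^i\varphi\,dv$ is relatively compact in $L^2_{\rm loc}$ for each $\varphi\in C_c^\infty(\R^3_v)$.
\item[(C2)] \cite{BD} For a bounded kernel of product form, the gain term satisfies $\|Q^+(f,f)\|_{\dot H^1_v}\ls\|\jb vf\|_{L^2_v}^2$.
\end{itemize}

\begin{proposition}[Local existence]\label{local}
If $0\le F_0\le C_0M^\lambda$, there is a suitable solution on a time interval depending only on $C_0$ and $\lambda$. Suitable solutions can be concatenated.
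\end{proposition}
\begin{proof}
Let $B_i=\min(|v-v_*|^\gamma,i)\,b\,\one_{\theta\ge1/i}$. By \eqref{canc}, $|S_i(\xi)|\ls|\xi|^\gamma$ and $S_i\to S$ pointwise. So Lemma \ref{coll} and \eqref{dual} hold uniformly in $i$.

Put $\Gamma=C_0M^{\lambda-Kt}$ for $t\le\lambda/2K$. If $K$ is large and $0\le G\le\Gamma$, then $\Gamma$ is a supersolution of the positivity preserving linear equation $(\pa_t+\T)F=Q_i(G,F)$. Hence the solution map $G\mapsto F$ preserves $\{0\le G\le\Gamma\}$. As $B_i$ is bounded, this map is a contraction for the norm $\sup_te^{-C_it}\|\cdot\|_{L^1}$. Its fixed point $F^i$ satisfies \eqref{LEI} for $B_i$ with equality. Taking $W=0$, we get
\begin{equation}\label{diss}
\int F^i_n(F^i_h-F^i)^2\,d\mathfrak m_l\,dvdxdt\le C\qquad(l\le i).
\end{equation}

Pass to a subsequence with $F^i\rightharpoonup F$ and $(F^i)^2\rightharpoonup\overline{F^2}$. By (C1) we may assume $F^i(t,x,\cdot)\rightharpoonup F(t,x,\cdot)$ for a.e.\ $(t,x)$. The left side of \eqref{diss} equals
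\[
\int(F^i)^2\int(F^i_n+F^i_*)\,d\mathfrak m_l-2\int F^iQ_l^+(F^i,F^i).
\]
For fixed $l$, the inner integral converges strongly. So does $Q_l^+(F^i,F^i)$, by (C2). Subtract from the limit the same expression for $F$, which is nonnegative. This gives
\[
\int\big(\overline{F^2}-F^2\big)\int F_*\,d\mathfrak m_l\le C .
\]
Letting $l\to\infty$ shows that $\overline{F^2}=F^2$ wherever $\int F\,dv>0$. Elsewhere $\overline{F^2}\le\Gamma F=0$. Thus $F^i\to F$ strongly. The equation and \eqref{LEI} pass to the limit by dominated convergence and Fatou's lemma.

Finally, convexity and weak continuity allow test functions that do not vanish at $t=T$, with the corresponding terminal term. This permits concatenation.
\end{proof}

\section{Averaging the collision frequency along orbits}

\subsection{The pericenter and the collision time}
Put $u=|x|^2$, $w=x\cdot v$ and $G(u')=2u'(E-V(u'))$. Then
\begin{equation}\label{G}
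w^2=G(u)-|\ell|^2,\quad\T u=2w,\quad\T w=G'(u),\quad0\le G'-2(E-V/a)\le C,\quad-G''\sim V'.
\end{equation}
Let $u_0\le u$ be the smallest nonnegative root of $G=|\ell|^2$. The invariant $\phi=V(u_0)$ is the potential at the pericenter. Define
\begin{gather*}
\Omega=\{\phi<a_2H\},\qquad y=\Phi-\min(\phi,a_2H)\ge0,\qquad\Sigma=\Omega\cap\{\tfrac12\le y\le1\},\\
d=\phi^{2/p-1},\qquad\vartheta=\sqrt d\,H^{-1/p}.
\end{gather*}
On $\Omega$ we have $y=V(u)-V(u_0)$. From \eqref{G} and the form of $V$ we obtain there
\begin{equation}\label{el}
\begin{gathered}
G'(u_0)\sim H,\qquad|\ell|^2\sim u_0H,\qquad G'(u_0)-G'(u)\sim y,\\
u-u_0\ls d(1+y)^2,\qquad y\ls H^{1-1/p}\sqrt{u-u_0}.
\end{gathered}
\end{equation}
If $y\le1$, then $G'\sim H$ on $[u_0,u]$. On $\Sigma$, $u-u_0\sim d\sim1/V'(u)$ and $w^2\sim Hd$. If $p>2$, then $u-u_0\ls y^{2/p}$.

Let $\chi,\tilde\chi$ be cutoff functions of $\phi/H$ supported in $\Omega$, with $\chi=1$ for $\phi\le a_1H$ and $\tilde\chi=1$ on $\operatorname{supp}\chi$. Set
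\begin{gather*}
\varpi=e^{-(\omega\cdot x)^2/2},\qquad\varpi_0=(1+|\omega\times\ell|^2/H)^{-1/2},\qquad f_\kappa=\vartheta^{-1}\frac\varpi{\varpi_0}e^{-\kappa y},\\
\bn=\vartheta H^{\gamma/2+s}\varpi_0\,e^{-\phi+|\omega|^2u_0/2},\qquad\tau=\big(\chi\bn+\tau_-^{-1}\big)^{-1}.
\end{gather*}
The invariant $\bn$ plays the role of the mean collision frequency, and $\tau$ is the collision time, capped at $\tau_-$.

\begin{lemma}\label{tau}
On $\Omega$ we have $f_2\ls\nu/\bn\ls f_{3/4}$ and $\tau\bn\ls1$. Everywhere,
\begin{equation}\label{taub}
\tau\ls H^Ne^\Phi\ \text{ for some }N,\qquad(1-\chi)\tau e^{y/2}\nu\ls1 .
\end{equation}
On short segments, $y(v+zh)\le2y+C\jb n$, and $\Psi=\log\tau$ satisfies
\begin{equation}\label{reg}
|\pa_z\Psi|\ls(\sqrt y+\jb n)|h|,\qquad|\pa_z^2\Psi|\ls(1+y)\jb n^3|h|^2,
\end{equation}
where $y=y(v)$. The functions $\phi$, $|\omega|u_0$ and $\log\bn$ satisfy \eqref{reg} at the points of the segment that lie in $\Omega$.
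\end{lemma}
\begin{proof}
We have $\rho=\varpi e^{-\Phi+|\omega|^2u/2}$. On $\Omega$, $H/(1+y)\ls\jb\tv^2\ls H$ and $|\omega|^2(u-u_0)\le y/8+C$. This proves the bounds on $\nu/\bn$. Where $\chi\ne1$ we have $\phi\ge a_1H$, and $|\omega|^2u=o(H)$. Thus $\bn$ and $e^y\nu$ are $O(1/\tau_-)$ there. The bound on $\tau\bn$ and \eqref{taub} follow.

On $\Omega$, implicit differentiation gives $G'(u_0)\na_vu_0=2(uv-wx-u_0v)$. Since $u_0|v|^2\le|\ell|^2$,
\[
|uv-wx-u_0v|^2=(u-2u_0)|\ell|^2+u_0^2|v|^2\le(u-u_0)|\ell|^2 .
\]
Differentiating once more and using $u_0V'(u_0)\ls\phi$, we get
\[
|\na_vu_0|^2\ls u_0(u-u_0)/H,\qquad|\na_v^2u_0|\ls u/H .
\]
Next, $V'(u_0)(u-u_0)\ls y\Phi/\phi$. For $p>2$ this follows from convexity. For $1<p<2$ it follows from concavity and $V'(u_0)/V'(u)\ls\Phi/\phi$. Consequently
\[
|\na_v\phi|^2\ls y,\qquad|\na_v^2\phi|\ls1+y .
\]
These formulas also show that $\phi$ is $C^2$ in $v$ where $u_0=0$.

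It follows that $|\pa_zy|\ls(\sqrt y+\jb n)|h|$ a.e.\ along any short segment, with $y$ evaluated at the running point. This gives the bound on $y(v+zh)$. It also gives \eqref{reg} for $\phi$, $|\omega|u_0$ and $\log\bn$; for $\varpi_0$ use $|\omega||x|\ls\sqrt H$. The bound for $\log\tau$ follows from $\tau\bn\ls1$ and $\tau\le\tau_-$.
\end{proof}

\subsection{Radial averaging}
A $C^1$ function $\zeta$ on $\Omega$, with $\na_v^2\zeta$ continuous, is \emph{tame} if
\[
|\na_v^i\zeta|\le CH^Ne^{C|\omega|u_0},\qquad i\le2,
\]
for some $C,N$. We write $f\preceq f'$ if $f\le f'+\T\zeta$ on $\Omega$ for a tame $\zeta$. Such relations can be added, and multiplied by nonnegative tame invariants.

\begin{lemma}\label{rad}
$1\preceq C\vartheta^{-1}\one_\Sigma$ and $\vartheta^{-1}e^{-y/8}\preceq C$.
\end{lemma}
\begin{proof}
Let $P=H^{1/p-1/2}$. For an invariant $d'\ge0$,
\[
\T\frac w{\sqrt{u-u_0+d'}}=\frac{G'(u)-w^2/(u-u_0+d')}{\sqrt{u-u_0+d'}}.
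\]
Take $d'=d$. By concavity $w^2\le G'(u_0)(u-u_0)$, so the numerator is at least $cHd/(u-u_0+d)-Cy$. By \eqref{el},
\[
\T\frac{Pw}{\sqrt{H(u-u_0+d)}}\ge c\vartheta^{-1}(1+y)^{-3}-C,
\]
which proves the second relation.

Now take $d'=0$. The numerator is the difference between $G'(u)$ and the mean of $G'$ on $[u_0,u]$. It is at most $-c\,[V(u)-V(\frac{u+u_0}2)]\le-cy$. Let $\chi_*(y)$ be a cutoff equal to $0$ for $y\le\frac12$ and to $1$ for $y\ge1$. Using $u\ls H^{2/p}$ and $\T y=2V'(u)w$, we find
\[
\T\frac{P\chi_*(y)w}{\sqrt{H(u-u_0)}}\le-c\chi_*\frac yH+C\vartheta^{-1}\one_\Sigma,\qquad
-\T\frac wH\le-c+C\frac yH\one_{y\ge1}.
\]
Adding a large multiple of the first inequality to the second proves the first relation.
\end{proof}

\subsection{Resonances}
If $\omega=0$, the functions $r$ and $Y$ below are defined to be zero. Suppose now that $\omega\ne0$, so $p>2$.

Let $E_0=E-V_0$ and $\se=|\ell|/E_0^{1/2+1/p}$. On $\Omega$, $\se$ lies in an interval $[0,\se_1]$ that does not contain the value of the circular orbits. Let $\mathcal S_t$ be the Hamiltonian flow and $\mathcal R_\varsigma$ the rotation of $(x,v)$ by the angle $\varsigma$ about $\ell$. If $\mathsf P$ is the time between consecutive apocenters, then $\mathcal S_{\mathsf P}=\mathcal R_\Theta$. By scaling, $\Theta=\Theta(\se)$.

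The return to the apocenter is transversal. Hence $\Theta$ is $C^1$ on $[0,\se_1]$ and analytic near each point of $(0,\se_1]$. Rescale an orbit with $u_0>1/2$ to $E_0=1$. Its period is then bounded, it stays at distance $\gs H^{-1/p}$ from the origin, and along it $|\na^2\Phi|\ls1$ and $|\na^3\Phi|\ls H^{1/p}$. By Gronwall's lemma and the implicit function theorem, the first two derivatives of $\mathsf P$, $\Theta$ and $\mathcal S_t$, $0\le t\le\mathsf P$, are bounded by a power of $H$ on $\Omega\cap\{u_0>1/2\}$.

\begin{lemma}\label{twist}
There are $N_1$ and sets $\mathcal E_j\subset[0,\se_1]$, $j\in\mathbb Z\setminus\{0\}$, with $\#\mathcal E_j\ls|j|$ and
$\operatorname{dist}(\se,\mathcal E_j)\ls|e^{ij\Theta(\se)}-1|^{1/N_1}$.
\end{lemma}
\begin{proof}
We first show that $\Theta'(0)\ne0$. Start the orbit at an apocenter on the $x_1$ axis, with $E_0=1$. For $\se=0$, both $x_1$ and $\zeta=\pa_\se x_2$ solve $\ddot\zeta=-c_0p|x_1|^{p-2}\zeta$, and $\zeta(0)=0$. The function $x_1$ is odd about $\mathsf P/2$. If $\Theta'(0)=0$, then $\zeta(\mathsf P)=0$. The odd part of $\zeta$ then vanishes, so $\dot\zeta(\mathsf P/2)=0$.

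Put $\xi=x_1/x_1(0)$. For $t<\mathsf P/2$, $\zeta$ is a nonzero multiple of
\[
\xi\int_\xi^1\frac{d\xi'}{\xi'^2\sqrt{1-\xi'^p}}=1+(I_p-1)\xi+o(\xi),\qquad I_p=\int_0^1\frac{(1-\xi^p)^{-1/2}-1}{\xi^2}\,d\xi .
\]
Since $I_p<I_2=1$, this contradicts $\dot\zeta(\mathsf P/2)=0$.

Thus $\Theta'$ has finitely many zeros, each of finite order. They cut $[0,\se_1]$ into intervals on which $|\Theta(\se)-\Theta(\se')|\gs|\se-\se'|^{N_1}$. Let $\mathcal E_j$ consist of the endpoints of these intervals and the solutions of $e^{ij\Theta}=1$. Starting from $\se$, move so that $\Theta$ approaches the nearest multiple of $2\pi/j$. One meets $\mathcal E_j$ within the asserted distance.
\end{proof}

Let $\alpha\in(s,2s)$ be the exponent fixed in \eqref{cusp} below, and let $\varrho_0\in(0,\frac12]$ be a parameter. Put
\[
\varrho=\varrho_0\exp\Big(-\frac{1+|\omega|^2/2}{2s-\alpha}\,\tilde\chi u_0\Big),\qquad\delta_2=c(\varrho/H)^{N_1}.
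\]
Let $r_j$ be a fixed cutoff function of $|e^{ij\Theta}-1|^2/\delta_2^2$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For small $c$, Lemma \ref{twist} gives
\begin{equation}\label{res}
r_j\ne0\quad\Longrightarrow\quad\big||\ell|-\se_*E_0^{1/2+1/p}\big|\le\varrho\quad\text{for some }\se_*\in\mathcal E_j .
\end{equation}
Let $\chi_0(u_0)$ be a cutoff equal to $0$ for $u_0\le1$ and to $1$ for $u_0\ge2$. We define the tame invariant
\[
r=\chi_0(u_0)r^\circ,\qquad r^\circ=\phi^3\sum_{j\ne0}j^{-4}r_j\ls\phi^3 .
\]

\begin{lemma}\label{avg}
With $C$ independent of $\varrho_0$,
\[
1\preceq C(\nu/\bn+r),\qquad e^{y/2}\nu/\bn\preceq C(1+r).
\]
The powers of $H$ in the tame bounds are also independent of $\varrho_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{tau}, it suffices to prove $1\preceq C(f_2+r)$ and $f_{1/4}\preceq C(1+r)$. If $\omega=0$, or on $\{u_0\le2\}$, we have $f_2\gs\vartheta^{-1}\one_\Sigma$ and $f_{1/4}\ls\vartheta^{-1}e^{-y/4}$. There Lemma \ref{rad} gives both relations without $r$.

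Let $\omega\ne0$ and $u_0>1/2$. For $f=f_2$ or $f_{1/4}$, set
\[
f^{(j)}=\frac1{2\pi}\int_0^{2\pi}f\circ\mathcal R_\varsigma\,e^{-ij\varsigma}d\varsigma .
\]
Only the factor $\varpi$ depends on $\varsigma$. Its mean is comparable to $(1+u|\omega\times\ell|^2/|\ell|^2)^{-1/2}$. By \eqref{el}, this is $\ls\varpi_0$ everywhere and $\gs\varpi_0$ on $\Sigma$. Hence
\[
f_2^{(0)}\gs\vartheta^{-1}\one_\Sigma,\qquad f_{1/4}^{(0)}\ls\vartheta^{-1}e^{-y/4}.
\]
Four integrations by parts give $|f^{(j)}|\ls j^{-4}\phi^3\vartheta^{-1}e^{-y/8}$. In the same way, the first two derivatives of $f^{(j)}$ in $(x,v)$ are $O(|j|^{-10}H^N)$. Therefore
\[
\zeta=\sum_{j\ne0}\frac{1-r_j}{e^{ij\Theta}-1}\int_0^{\mathsf P}f^{(j)}\circ\mathcal S_t\,dt
\]
is tame on $\{u_0>1/2\}$. As $f^{(j)}\circ\mathcal S_{\mathsf P}=e^{ij\Theta}f^{(j)}$,
\[
|f-f^{(0)}-\T\zeta|=\Big|\sum_{j\ne0}r_jf^{(j)}\Big|\ls r^\circ\vartheta^{-1}e^{-y/8}.
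\]
Lemma \ref{rad} now gives both relations with $r^\circ$ in place of $r$. We patch the two regions with the invariants $\chi_0$ and $1-\chi_0$.
\end{proof}

The next lemma will pay for the term $r$.

\begin{lemma}[Escape from resonances]\label{esc}
There is an invariant $Y$ on $\R^6$, with $0\le Y\le C$, such that on short segments
\[
|Y_h-Y|\le C\Phi\jb n^3|h|^{\min(\alpha,1)},\qquad|\pa_z^iY|\le e^{o(\Phi)}\jb n^6|h|^i\quad(i=1,2),
\]
and, on $\operatorname{supp}\chi$,
\[
\int_{|h|\le1}M_n(Y_h-Y)\dm\ge c\varrho_0^{\alpha-2s}\phi^5r\,\bn\,\vartheta^{-1}\one_\Sigma-C\Phi^2\nu .
\]
The constants $c,C$ do not depend on $\varrho_0$; the factor $e^{o(\Phi)}$ does.
\end{lemma}
\begin{proof}
\emph{Step 1: A one-dimensional inequality.}
Let $\mathsf f\ge0$ be a function on $\R^2$ that is smooth off the origin, equals $|X|^\alpha$ for $|X|\le1$, and is constant for $|X|\ge2$. Let $\mathfrak j(z)\sim z^{-1-2s}$, with the constants of \eqref{J}, and let $z_0\le1$. We claim that, if $\alpha$ is close enough to $2s$, then for $X\ne0$ and $\mathsf b\in\R^2$
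\begin{multline}\label{cusp}
\int_0^{z_0}\big[\mathsf f(X+z\mathsf b)+\mathsf f(X-z\mathsf b)-2\mathsf f(X)\big]\mathfrak j\,dz\\
\ge c|\mathsf b|^{2s}|X|^{\alpha-2s}\one_{|X|\le1}-Cz_0^{-2s}(1+|\mathsf b|^2).
\end{multline}
For $|X|>1$ the bracket is at least $-C|z\mathsf b|^2$, which suffices. For $|X|\le1$ we may replace $\mathsf f$ by $|\cdot|^\alpha$ and integrate over $(0,\infty)$, at the cost of the last term. There is $K=K(s)$ such that the bracket is then at least $-C|X|^{\alpha-2}|z\mathsf b|^2$ for $|z\mathsf b|\le K|X|$, and at least $|z\mathsf b|^\alpha$ otherwise. So the integral is at least
\[
\Big(\frac c{2s-\alpha}-C\Big)|\mathsf b|^{2s}|X|^{\alpha-2s},
\]
with $c,C$ uniform in $\alpha\in(s,2s)$. This proves \eqref{cusp} and fixes $\alpha$.

\emph{Step 2: Definition of $Y$.}
For $\se_*\in[0,\se_1]$ put $\xi=\jb\ell-\jb{\se_*E_0^{1/2+1/p}}$ and $X_{\se_*}=(\xi,\varrho)$. Set
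\[
Y=\sum_{j\ne0}j^{-4}\sum_{\se_*\in\mathcal E_j}\mathsf f(X_{\se_*}).
\]
By $|x|^2\ls\Phi$ and Lemma \ref{tau}, $|\pa_z^iX_{\se_*}|\ls\Phi\jb n^3|h|^i$ on short segments for $i=1,2$. The function $\mathsf f$ is H\"older continuous of order $\min(\alpha,1)>s$, and $1/\varrho=e^{o(\Phi)}$. This gives the pointwise bounds on $Y$.

In the collision integral, replace $X_{\se_*}(v+h)$ by its first-order Taylor polynomial. The error in $\mathsf f$ is $O(\Phi\jb n^3|h|^{2\min(\alpha,1)})$, which contributes $O(\Phi\nu)$. Apply \eqref{cusp} on each line through the origin of $(n-\tv)^\perp$, with $z_0=\min(1,|n-\tv|)$. By \eqref{up}, the negative terms add up to at least $-C\Phi^2\nu$.

\emph{Step 3: The gain.}
Consider a point of $\Sigma\cap\operatorname{supp}\chi$ with $u_0\ge1$ and $r_j\ne0$. Take $\se_*$ from \eqref{res}, so that $|X_{\se_*}|\le\sqrt2\varrho\le1$. There $u\sim u_0$, $|v|^2\sim|\tv|^2\sim H$, and
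\[
\na_v\xi=c_1v-\frac w{\jb\ell}\,x,\qquad|c_1|\ls\sqrt{u/H}.
\]
Hence $|\na_v\xi|\ls\sqrt u$ and $|\na_v\xi\times v|\sim\sqrt{Hd}$. In particular $|\na_v\xi|\gs\sqrt d$.

For all $|n|\le1$ we get $|\na_v\xi\times(\tv-n)|\ge c\sqrt{Hd}-Cu$. For those $n$ at distance at least $\frac12$ from the line $\tv+\R\na_v\xi$, we also get $|\na_v\xi\times(\tv-n)|\gs\sqrt d$. These $n$ form a subset of the unit ball of measure $\gs1$. For them, the projection of $\na_v\xi$ on $(n-\tv)^\perp$ has length
\[
\gs\max\big(\sqrt{d/H},\ \sqrt d-Cu/\sqrt H\big)\gs d/u\gs1/\phi .
\]
The positive terms in \eqref{cusp} therefore add up to at least $c\,\nu\phi^{-5}\varrho^{\alpha-2s}r$ on $\Sigma\cap\operatorname{supp}\chi$. On this set $\nu\gs\bn\vartheta^{-1}e^{-|\omega|^2u_0/2}$ and $\varrho^{\alpha-2s}=\varrho_0^{\alpha-2s}e^{(1+|\omega|^2/2)u_0}$. Since $e^{u_0}\gs\phi^{10}$, the lemma follows.
\end{proof}

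\section{Far-field barriers}
A function $Z$ is \emph{negligible} if $Z$, $\na_vZ$ and $\na_v^2Z$ tend to $0$ as $H\to\infty$, uniformly in $t$. Multiplying by a cutoff function of $H$, we can make these three quantities as small as we wish everywhere, without changing $Z$ for large $H$. We always do so.

By \eqref{G}, $1+\T w\le0$ if $\Phi\ge aE+C$. At the other points $1+\T w\ls H$ and $\nu\ge e^{-(a+o(1))H}$. Hence
\begin{equation}\label{vir}
\tau_+^{-1}\le o(1)\nu-\T(w/\tau_+)\qquad\text{as }H\to\infty,
\end{equation}
and $w/\tau_+$ is negligible. We also note that $M_nM_h=MM_*$ gives
\[
Q(M,Me^\Psi)=\rho\,\cG[\Psi]\,Me^\Psi,\qquad\cG[\Psi]=\int\mu(v_*)\big(e^{\Psi_h-\Psi}-1\big)\dm .
\]

\subsection{Barriers depending on the energy}
\begin{lemma}\label{enb}
Let $\psi(t,H)$ be smooth and concave in $H$, with $0<m_-\le\pa_H\psi\le m_+<1$ and $\pa_H^2\psi$ bounded. Assume $Me^\psi\ls M^\lambda$ for some $\lambda>0$. For each $K>0$ there are an admissible $W\sim Me^\psi$ and $H_0$ such that
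\[
\cP W\ge(\pa_t\psi+c\nu+K/\tau_+)W\quad(H\ge H_0),\qquad\cP W\ge(\pa_t\psi-C)W\quad(H\le H_0).
\]
\end{lemma}
\begin{proof}
Let $W=Me^{\psi+Z}$, where $Z$ is $-(K+1)w/\tau_+$ cut off so that $|\na_v^iZ|\le\eps'$ for $i\le2$. Fix a point, and let $m_0=\pa_H\psi$ there. Write $\mu_*=\mu(v_*)$ and $\mu_n=\mu(n)$. By \eqref{en}, $\mu_*e^{m_0(H_h-H)}=\mu_*^{1-m_0}\mu_n^{m_0}$. Concavity, \eqref{tay} and \eqref{up} give
\[
\cG[\psi+Z]\le\cG[m_0H]+C\eps'\jb\tv^{\gamma+2s}.
\]
Moreover,
\[
\cG[m_0H]=m_0\int(\mu_n-\mu_*)\dm-\int\big[(1-m_0)\mu_*+m_0\mu_n-\mu_*^{1-m_0}\mu_n^{m_0}\big]\dm .
\]
The first term is $O(\jb\tv^\gamma)$ by \eqref{canc}. The bracket is nonnegative, and it is $\gs1$ for $|v_*|\le1$, $|h|\ge3$. Take $\eps'$ small and use \eqref{low} and Lemma \ref{coll}(b). For some $R$ we get
\[
Q(M,W)+\cN(W,M)\le\big(-c\nu+C\rho\one_{|\tv|\le R}\big)W .
\]
Since $\rho\one_{|\tv|\le R}\ls e^{-H}=o(1/\tau_+)$, \eqref{vir} completes the proof.
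\end{proof}

\subsection{The barrier depending on the collision time}
Let $\lambda_1,\lambda_2$ be as in Theorem \ref{main}, with $\lambda_2>0$. Choose $\lambda\in(\lambda_0,\lambda_1)$ with $\lambda_2<3\lambda-2$, and set
\begin{gather*}
m=3(1-\lambda),\qquad k_1=\frac{2m}{3a_+},\qquad k=\frac{k_1}{1-2\eta},\qquad\delta_0=\eta k,\\
m(t)=m-\tfrac12(\lambda_1-\lambda)(1+t)^{-\delta_0},\qquad\mathsf d=\nu+H(1+t)^{-1-\delta_0}.
\end{gather*}
Then $ak\le m\le(1-6\eta)k$ and $\frac56m\le m(t)\le m$. The number $k$ is small when $\lambda_0$ is close to $1$; in particular we assume $k\le1/4$. For constants $L\ge1$ and $A\ge30/a$, define
\[
\st=Lt+(H+A^2)^A,\qquad
\psi_1=m(t)H-(1-\eta)k\log\st+k\log\frac{1+\st/\tau_-}{1+\st/\tau_+}.
\]
We have $0\le\pa_H\log\st\le1/A$, $|\pa_H^2\log\st|\le1$ and $ka_+\le0.69m$. Therefore
\begin{equation}\label{slope}
m/10\le\pa_H\psi_1\le2m,\qquad|\pa_H^2\psi_1|\ls k .
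\end{equation}

\begin{proposition}\label{bar}
One can fix $L$, $A$ and $\lambda_0$ so that the following holds for all choices of the remaining parameters. There are an admissible
\[
W_1\sim Me^{\psi_1}(1+\tau/\st)^{-k}
\]
and $H_0$ such that $\cP W_1\gs\mathsf dW_1$ for $H\ge H_0$, and $\cP W_1\ge-CW_1$ for $H\le H_0$.
\end{proposition}
\begin{proof}
In this proof $c$ and $C$ do not depend on $L,A,\varrho_0,k,a_+,\lambda_1$. Put
\[
q=\frac\tau{\st+\tau},\qquad\tilde q=\frac\tau{\sqrt{\st(\st+\tau)}},\qquad D_1=q\chi\bn,\qquad D_2=\tilde q\chi\bn .
\]
Then
\begin{equation}\label{qq}
q\le\tilde q\le\min\big(\tau/\st,\sqrt{\tau/\st}\big),\quad(1+\tau/\st)^k\le1+2k\tilde q,\quad D_2\le1/\st,\quad D_2^2\le D_1/\st .
\end{equation}
We take
\[
W^\circ=Me^\Psi,\qquad\Psi=\psi_1+Z-k\log(1+\tau/\st),\qquad W_1=(1-kq\chi\phi^{-2}Y)W^\circ .
\]
The function $Z$ will be chosen in Step 4, with $|\na_v^iZ|\le k$ for $i\le2$. For small $k$ we have $W^\circ/2\le W_1\le W^\circ$. Both $\log W^\circ$ and $\log q$ satisfy \eqref{reg}. Together with Lemma \ref{esc}, this shows that $W_1$ is admissible.

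\emph{Step 1: Short jumps.}
The function $-\log(1+e^X)$ is concave. So $\Psi_h-\Psi\le\widetilde\Psi_h-\widetilde\Psi$, where $\widetilde\Psi=\psi_1+Z-kq\log(\tau/\st)$ and $q$ is frozen at $v$. By \eqref{reg} and \eqref{slope},
\[
|\pa_z\widetilde\Psi|\le Ck(\jb n+q\sqrt y)|h|,\qquad|\pa_z^2\widetilde\Psi|\le Ck(1+qy)\jb n^3|h|^2 .
\]
By \eqref{tay}, the range $|h|\le1$ contributes to $\rho\cG[\Psi]$ at most
\[
Ck(1+qy)e^{Cq\sqrt y}\nu\le Ck(1+qe^{y/2})\nu .
\]

\emph{Step 2: Long jumps.}
Let $\Delta=(\psi_1)_h-\psi_1+2k$. By \eqref{qq},
\[
e^{\Psi_h-\Psi}-1\le(e^\Delta-1)+2k\tilde qe^\Delta .
\]
By \eqref{en} and \eqref{slope}, we always have $\Delta\le k(|v_*|^2+2)$. We have $\Delta\le-1$ if $|v_*|\le1$ and $|h|\ge Ck^{-1/2}$. By \eqref{up} and \eqref{low}, the range $|h|>1$ therefore contributes at most
\[
Ck(1+\tilde q)\nu-ck^s\nu\one_{|\tv|\ge R}
\]
for some $R$ depending on $k$.

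Next, Lemma \ref{coll}(b) gives
\[
\cN(W_1,M)\le C_ke^{-c_k|\tv|^2}\rho(1+\tau/\st)^kW^\circ .
\]
After enlarging $R$, this is at most $k(1+\tilde q)\nu W^\circ$ for $|\tv|\ge R$. For $|\tv|\le R$, both $\nu$ and $\rho(1+\tau/\st)^k$ are $O(e^{-H}\tau_-^k)=o(1/\tau_+)$.

\emph{Step 3: The resonant term.}
Let $U=kq\chi\phi^{-2}W^\circ$, so that $W_1=W^\circ-YU$. On $\Omega$ we have $\Phi\le\phi(1+y)$. Lemma \ref{tau} then gives, on short segments,
\[
|\pa_z^iU(v+zh)|\le Ckq\,\Phi^{-2}e^{y/4+C|n|}|h|^iW^\circ(v),\qquad i\le2 .
\]
In $Q(M,YU)$, the long jumps and the term $S_MYU$ contribute at least $-C\nu U$. For short jumps we write
\[
(YU)_h-YU=U(Y_h-Y)+Y(U_h-U)+(Y_h-Y)(U_h-U).
\]
We apply Lemma \ref{esc} to the first term and \eqref{tay} to the second. The third is absolutely integrable because $1+\min(\alpha,1)>2s$. Thus
\[
Q(M,YU)\ge\big(c\varrho_0^{\alpha-2s}kD_1\phi^3r\,\vartheta^{-1}\one_\Sigma-Ckqe^{y/4}\nu\big)W^\circ .
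\]

\emph{Step 4: Choice of $Z$.}
The factor $W_1/W^\circ$ is an invariant and is nondecreasing in $t$. Also
\[
\pa_t(\Psi-Z)=m'(t)H+kL\Big(\frac\eta\st-\frac1{\st+\tau}+\frac1{\st+\tau_-}-\frac1{\st+\tau_+}\Big),
\]
and $\frac1{\st+\tau}-\frac1{\st+\tau_-}\le D_1$ by the definition of $\tau$. By \eqref{taub}, $(1-\chi)\tilde qe^{y/2}\nu\le C/\st$. Collecting Steps 1--3, we obtain for large $H$
\begin{equation}\label{sum}
\begin{aligned}
\frac{\cP W_1}{W_1}\ge{}&(\pa_t+\T)Z+m'(t)H+(ck^s-Ck)\nu+k\frac{\eta L-C}\st-\frac{kL+1}{\tau_+}\\
&-kLD_1-Ck\tilde q\chi e^{y/2}\nu+c\varrho_0^{\alpha-2s}kD_1\phi^3r\,\vartheta^{-1}\one_\Sigma .
\end{aligned}
\end{equation}
Multiply the two relations of Lemma \ref{avg} by $D_1$ and $D_2$, and the first relation of Lemma \ref{rad} by $D_1\phi^3r$. By \eqref{qq} and $r\ls\phi^3$, we have $D_2r\le1/\st+CD_1\phi^3r$. Hence
\begin{align*}
D_1&\le C(\nu+D_1r)+\T(D_1\zeta_1),\\
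\tilde q\chi e^{y/2}\nu&\le C(1/\st+D_1\phi^3r)+\T(D_2\zeta_2),\\
D_1\phi^3r&\le CD_1\phi^3r\,\vartheta^{-1}\one_\Sigma+\T(D_1\zeta_3),
\end{align*}
with tame $\zeta_i$. These inequalities hold on all of $\R^6$, since $D_1$ and $D_2$ contain the factor $\chi$.

On $\Omega$ we have $\tilde q\bn\ls(\bn/\st)^{1/2}$, and $\bn^{1/2}$ absorbs the factor $e^{C|\omega|u_0}$. So the functions $D_i\zeta_j$ and their first two $v$-derivatives are $O(H^N\st^{-1/2})$, with $N$ independent of $A,L,\varrho_0$. They are negligible if $A>2N$. Since $|\pa_tD_i|\le LD_i/\st$, their time derivatives are then $o(1)/\st$.

Let $Z$ be the linear combination of these three functions and $w/\tau_+$ that cancels the $\T$-terms when the three inequalities and \eqref{vir} are inserted in \eqref{sum}. For large $H$ we get
\[
\frac{\cP W_1}{W_1}\ge m'(t)H+\big(ck^s-CLk-o(1)\big)\nu+k\frac{\eta L-C}\st+k\big(c\varrho_0^{\alpha-2s}-CL\big)D_1\phi^3r .
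\]
We choose first $L$ large, then $\varrho_0$ small, and then $A$ large; we also require $\eta A$ to exceed the exponent in \eqref{taub}. Finally, since $s<1$, we choose $\lambda_0$ so close to $1$ that $CLk\le ck^s/2$. This proves the bound for $H\ge H_0$. On $\{H\le H_0\}$ all the terms above are bounded uniformly in $t$.
\end{proof}

\subsection{The quadratic term}
Apply Lemma \ref{enb} with $K=k_1$ to $\psi=m(t)H-k_1\log(t+\tau_+)$. This function is concave in $H$, with slope in $[m/6,m]$. Call the resulting barrier $W_2$, and put $W_*=W_1+W_2$. After enlarging $H_0$,
\begin{equation}\label{Wstar}
\cP W_*\gs\mathsf dW_*\quad(H\ge H_0),\qquad\cP W_*\ge-CW_*\quad(H\le H_0).
\end{equation}
Moreover $W_*(0)\gs M^{\lambda_1}$, and $W_*\gs(1+t)^{-k_1}$ for $H\le H_0$.

\begin{lemma}\label{quad}
$W_*\ls(1+t)^{-k_1}M^{1-m}$ and $\cN(W_*,W_*)\ls\mathsf dW_*$. Also
\[
(1+t)^{-k_1}\cN(M^{1-m},W)\ls\mathsf dW
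\]
for every admissible $W\sim M^{\lambda'}$ with $0<\lambda'\le1-m$.
\end{lemma}
\begin{proof}
Since $a_-\ge(1-\eta)a_+$, the ratio $(1+\st/\tau_-)/(1+\st/\tau_+)$ lies between $1$ and $C(1+t)^\eta$. Put
\[
\overline W=M^{1-m(t)}\st^{-(1-\eta)k}(1+t)^{\eta k}.
\]
Then $W_1\ls\overline W$. Treating $t\ge(H+A^2)^A$ and $t\le(H+A^2)^A$ separately, we also get $W_2\ls\overline W$. Hence
\[
(1+t)^{-\eta k}(1+\tau/\st)^{-k}\,\overline W\ls W_*\ls\overline W\le(1+t)^{-k_1}M^{1-m}.
\]
By \eqref{en}, $\max(H_n,H_h)\ge H/2$. Therefore $\overline W_n\overline W_h\ls(1+t)^{-k_1}M_*^{1-m}\,\overline W$.

Let $\mathsf s=\rho(1+t)$. From \eqref{taub} and $\st\ge(1+t)^{1-\eta}H^{\eta A}$ we get $\tau/\st\le e^{o(\Phi)}(1+t)^\eta/\mathsf s$. Lemma \ref{coll}(a) now bounds both $\cN(W_*,W_*)/W_*$ and $(1+t)^{-k_1}\cN(M^{1-m},W)/W$ by
\[
e^{o(\Phi)}\jb\tv^{\gamma+2s}\rho^{1-m}(1+t)^{-(1-4\eta)k}(1+1/\mathsf s)^k .
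\]
Use $e^{o(\Phi)}\ls\rho^{-\delta_0}$ and $m+2\delta_0\le(1-4\eta)k$. The last expression is then
\[
\ls\jb\tv^{\gamma+2s}(1+t)^{-1-\delta_0}\,\mathsf s^{1-m-\delta_0}(1+1/\mathsf s)^k\ls\jb\tv^{\gamma+2s}(1+t)^{-1-\delta_0}(1+\mathsf s).
\]
By (A3), this is $\ls\mathsf d$.
\end{proof}

\subsection{Reduction to the core}
Put $\kappa=(\lambda-\lambda_2)/a_+$. Then $\kappa-k_1=(1-m-\lambda_2)/a_+>0$. Fix $\kappa_1\in(k_1,\kappa)$. Two applications of Lemma \ref{enb}, with $K=\kappa+1$, give an admissible
\[
W_3\sim(1+t)^{-\kappa}M^{\lambda_2}+(1+t)^{-\kappa_1}M^{1-m}.
\]
Enlarge $H_0$ once more. Then $\cP W_3\gs\mathsf dW_3$ where $H\ge H_0$ and $\tau_+\le1+t$, and $\cP W_3\ge-CW_3$ where $H\le H_0$. Define the core $\mathcal K=\{H\le H_0\}$ and
\[
\mathsf E(T)=\operatorname*{ess\,sup}_{0<t<T}\,(1+t)^{\kappa_1}\|g(t)\|_{L^\infty(\mathcal K)},\qquad\mathsf E(0)=0 .
\]

\begin{proposition}\label{far}
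There are $\eps_1,C>0$ with the following property. Let $F$ be a suitable solution on $[0,T']$ with datum \eqref{data}, and let $0\le T\le T'\le T+1$. If $\eps+\mathsf E(T)\le\eps_1$, then
\[
|g|\le C(\eps+\mathsf E(T))\min(W_*,W_3)\qquad\text{on }[0,T'].
\]
\end{proposition}
\begin{proof}
Let $\mathcal A(t)=K(\eps+\mathsf E(T))(1+e^{K(t-T)})$ with $K$ large. We apply Lemma \ref{comp} to $\mathcal AW_*$. This function dominates $|g|$ at $t=0$, and on $\mathcal K$ for $t\le T$. Outside $\mathcal K$, \eqref{Wstar} and Lemma \ref{quad} give $\cP(\mathcal AW_*)\ge\mathcal A^2\cN(W_*,W_*)$ if $\eps_1$ is small. On $\mathcal K$ for $t\ge T$, the same inequality follows from $\mathcal A'\ge K\mathcal A/2$. Thus $|g|\le\mathcal AW_*$.

Where $\tau_+\ge1+t$, this bound implies
\[
|g|\ls\mathcal A(1+t)^{-k_1}\tau_+^{k_1-\kappa}M^{\lambda_2}\ls\mathcal AW_3 .
\]
By Lemma \ref{quad}, it also implies $\cN(|g|,W_3)\ls\mathcal A\mathsf dW_3$ everywhere. The preceding argument now applies to $K'\mathcal AW_3$ with $K'$ large, because outside $\mathcal K$ the differential inequality is needed only where $\tau_+\le1+t$.
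\end{proof}

\section{Control of the core and nonlinear stability}
Write $F=M+\epsilon f$. Adding the two inequalities \eqref{LEI} for $W=M$ gives
\begin{equation}\label{fsys}
\begin{gathered}
(\pa_t+\T)f=Q(F,f)+Q(f,M),\\
(\pa_t+\T)f^2+\int F_n(f_h-f)^2\dm\le Q(F,f^2)+S_Ff^2+2fQ(f,M).
\end{gathered}
\end{equation}
We also allow $\epsilon=0$, that is, $F=M$.

Suppose $F\gs1$ within distance $2$ of $v$. Restrict \eqref{J} to $1\le|n-\tv|\le2$ and exchange the order of integration. This gives
\begin{equation}\label{coer}
\int F_n(f_h-f)^2\dm\gs\int_{h\in\R^3,\ |h|\le1}|f(v+h)-f(v)|^2|h|^{-3-2s}dh .
\end{equation}

\subsection{Compactness and a Liouville theorem}
\begin{lemma}\label{cpt}
Let $f^i$ satisfy \eqref{fsys} on a time interval, with $F^i\ge0$, $\epsilon_i\to0$ and $|f^i|\ls M^{\lambda_2}$ locally uniformly in time. Then a subsequence converges a.e.\ to a solution of \eqref{fsys} with $F=M$.
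\end{lemma}
\begin{proof}
On any compact set $F^i\ge M/2$ for large $i$. So \eqref{fsys} and \eqref{coer} bound $f^i$ locally in $L^2_{t,x}H^s_v$. By \eqref{dual} and (C1), the velocity averages of $f^i$ are compact. Hence $f^i$ is compact in $L^2_{\rm loc}$. We pass to the limit by dominated convergence and Fatou's lemma.
\end{proof}

\begin{lemma}\label{liou}
Let $f$ satisfy \eqref{fsys} with $F=M$ on $(-\infty,0)$. If $|f|\ls M^{3/4}$ and $\int(1,E,\ell)f\,dxdv=0$ for a.e.\ $t$, then $f=0$.
\end{lemma}
\begin{proof}
Test the inequality with $\chi_R/M$, where $\chi_R$ is a cutoff function of $H/R$ equal to $1$ near $0$. We have $Q_M^*(\chi_R/M)=Q(M,\chi_R)/M$. Here $Q(M,\chi_R)$ is bounded by a power of $H$ and tends to $S_M$. Therefore $\frac d{dt}\int f^2/M+\mathcal I\le0$, where, with $\varphi=f/M$,
\begin{align*}
\mathcal I&=\int\frac1M\Big[\int M_n(f_h-f)^2\dm-2S_Mf^2-2fQ(f,M)\Big]dvdx\\
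&=\frac12\int MM_*(\varphi_h+\varphi_n-\varphi-\varphi_*)^2\dm\,dvdx .
\end{align*}
For the bounded kernels $B_i$, the last identity is the usual formula for the linearized Dirichlet form. It passes to $B$ by monotone convergence in the two squares, and by Lemma \ref{coll}(b) and dominated convergence in the other terms.

So $\int f^2/M$ is nonincreasing and bounded, and $\mathcal I$ is integrable in time. By Lemma \ref{cpt}, a subsequence of $f(\cdot-i)$ converges to some $f^\infty$ with $\mathcal I=0$. Hence $f^\infty/M=\mathsf a+\mathsf b\cdot v+\mathsf c|v|^2$, with coefficients depending on $(t,x)$, and $(\pa_t+\T)(f^\infty/M)=0$.

We recall the classification of such functions; see \cite{CDHMMS,HJL}. After mollifying in time,
\[
\na\mathsf c=0,\qquad\na^{\rm sym}\mathsf b=-\mathsf c'\,\mathbb I,\qquad\pa_t\mathsf b+\na(\mathsf a-2\mathsf c\Phi)=0,\qquad\pa_t\mathsf a=\mathsf b\cdot\na\Phi .
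\]
The first three equations give $\mathsf b=\mathsf b_0(t)+Rx-\mathsf c'x$ with a constant skew matrix $R$. They also show that $\mathsf a-2\mathsf c\Phi$ is a polynomial of degree at most $2$ in $x$. By the last equation, $\mathsf c'(2\Phi+x\cdot\na\Phi)-\mathsf b_0\cdot\na\Phi$ is such a polynomial too. Since $p>1$ and $p\ne2$, its even and odd parts give $\mathsf c'=0$ and $\mathsf b_0=0$. Thus $f^\infty/M$ is a constant linear combination of $1,E,\ell$.

The moment conditions force $f^\infty=0$. So $\int f^2/M\to0$ as $t\to-\infty$, and monotonicity gives $f=0$.
\end{proof}

\subsection{A De Giorgi lemma}
\begin{lemma}\label{DG}
Given $C_*$, there are a compact set $\mathcal K'\subset\R^6$ and $\epsilon_*>0$ with the following property. Let $F=M+\epsilon f$ be suitable on $[t_*,0]$, with $0<\epsilon\le\epsilon_*$, and extend $f$ by zero to $t<t_*$. Assume that $|f|\le C_*M^{\lambda_2}$ on $(-3,0)$, and that either $t_*\le-3$ or $|f(t_*)|\le1/8$. Then
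\[
\|f\|_{L^1((-2,0)\times\mathcal K')}\le\epsilon_*\quad\Longrightarrow\quad\|f\|_{L^\infty((-1,0)\times\mathcal K)}\le1/4 .
\]
\end{lemma}
\begin{proof}
Choose a bounded smooth $\Xi\ge0$ that vanishes on $[-1,0]\times\mathcal K$ and equals $2C_*$ outside $(-2,0]\times\mathcal K'$. For $l\in[\frac18,\frac14]$ let $U=(f-l-\Xi)_+$. This function is bounded, is supported in $[-2,0]\times\mathcal K'$, and vanishes at the initial time.

Apply \eqref{LEI} with $W=M+\epsilon(l+\Xi)$. The source term $Q(f,M)+Q(F,l+\Xi)-(\pa_t+\T)\Xi$ is bounded on $\mathcal K'$. Hence
\begin{equation}\label{U}
(\pa_t+\T)U^2+\int F_n(U_h-U)^2\dm\le Q(F,U^2)+CU .
\end{equation}
Integrating and using \eqref{coer}, we get $\|U\|_{L^2_{t,x}H^s_v}^2\ls\|U\|_{L^1}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{bes}
\|U^2\|_{L^1_{t,x}B^s_{1,\infty}(\R^3_v)}\ls\|U\|_{L^2}\|U\|_{L^2_{t,x}H^s_v}\ls\|U\|_{L^1}.
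\end{equation}

Fix $\max(2s,2-s)<\mathsf h<2$ and $\mathsf q>14/(2-\mathsf h)$. For $0\le\xi\in C_c^\infty((-2,0)\times\R^6)$, let $\varphi\ge0$ solve
\[
-(\pa_t+v\cdot\na_x+\Delta_v)\varphi=\xi,\qquad\varphi|_{t=0}=0 .
\]
The $i$-th $v$-derivatives of Kolmogorov's Gaussian kernel at time $t$ have $L^{\mathsf q'}$ norm $O(t^{-i/2-6/\mathsf q})$. Since $t^{-\mathsf h/2-6/\mathsf q}\in L^{\mathsf q'}(0,2)$, we get $\|\varphi\|_{L^\infty_{t,x}C_v^{\mathsf h}}\ls\|\xi\|_{L^{\mathsf q}}$. Testing \eqref{U} with $\varphi$ gives
\[
\int U^2\xi\le\int U^2\big(Q_F^*\varphi-\na\Phi\cdot\na_v\varphi-\Delta_v\varphi\big)+C\int U\varphi\ls\|U\|_{L^1}\|\xi\|_{L^{\mathsf q}}.
\]
Here we used \eqref{dual}, and for $\Delta_v\varphi$ we used \eqref{bes} and $\mathsf h+s>2$. Thus $\|U^2\|_{L^{\mathsf q'}}\ls\|U\|_{L^1}$.

For the levels $l_i=\frac14-2^{-i-3}$, the numbers $I_i=\|U_i\|_{L^1}$ satisfy
\[
I_{i+1}\le(l_{i+1}-l_i)^{1-2\mathsf q'}\int U_i^{2\mathsf q'}\le C^{i+1}I_i^{\mathsf q'}.
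\]
So $I_i\to0$ if $I_0$ is small, and $f\le1/4$ on $(-1,0)\times\mathcal K$. The same argument applies to $-f$.
\end{proof}

\subsection{Proof of the stability theorem}
\begin{proposition}\label{core}
There are $\eps_2,C_2>0$ such that, for every suitable solution on $[0,T]$ with datum \eqref{data}, the bound $\eps+\mathsf E(T)\le\eps_2$ implies $\mathsf E(T)\le C_2\eps$.
\end{proposition}
\begin{proof}
Otherwise there are solutions $M+g^i$ on $[0,T_i]$ with $\mathsf E_i:=\mathsf E(T_i)\to0$ and $\eps_i/\mathsf E_i\to0$. Choose $t_i\in(0,T_i]$ such that
\[
f^i(t)=\mathsf E_i^{-1}(1+t_i)^{\kappa_1}g^i(t_i+t),
\]
extended by zero to $t<-t_i$, satisfies $\|f^i\|_{L^\infty((-1,0)\times\mathcal K)}\ge1/2$. By Proposition \ref{far}, for $-t_i\le t\le0$,
\[
|f^i(t)|\ls(1+t_i)^{\kappa_1}\min\Big\{M^{1-m},\ \frac{M^{\lambda_2}}{(1+t_i+t)^\kappa}+\frac{M^{1-m}}{(1+t_i+t)^{\kappa_1}}\Big\}.
\]
By Lemma \ref{cpt}, a subsequence converges a.e.\ to some $f$.

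If $t_i\to\infty$, then $f$ solves \eqref{fsys} with $F=M$ on $(-\infty,0)$, and $|f|\ls M^{1-m}$ because $\kappa>\kappa_1$. If $t_i$ is bounded, the initial values of $f^i$ tend to zero. Then $f$, extended by zero, has the same two properties. In both cases the five moments of $f$ vanish, and $m\le1/4$. Lemma \ref{liou} gives $f=0$. For large $i$, Lemma \ref{DG} then yields $\|f^i\|_{L^\infty((-1,0)\times\mathcal K)}\le1/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\lambda_2>0$, since the case $\lambda_2=0$ follows from that of a small $\lambda_2$. Choose $\lambda,a_+,\kappa_1$ so close to $\lambda_1,a,\kappa$ that $\kappa_1\ge(\lambda_1-\lambda_2)/a-\delta$.

Let $F$ be a suitable solution, and suppose $\mathsf E(T)\le C_2\eps$; this holds for $T=0$. For $T\le T'\le T+1$ in the interval of existence, Proposition \ref{far} gives $\mathsf E(T')\le C(1+C_2)\eps$. If $\eps_0$ is small, Proposition \ref{core} improves this to $\mathsf E(T')\le C_2\eps$. By induction, $\mathsf E\le C_2\eps$ on the whole interval of existence. Proposition \ref{far} then yields
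\begin{equation}\label{final}
|g|\ls\eps(1+t)^{-\kappa_1}M^{\lambda_2},\qquad|g|\ls\eps(1+t)^{-k_1}M^{1-m}.
\end{equation}
The first bound is \eqref{decay}. The second gives $F\le2M^{1-m}$ for small $\eps_0$. So Proposition \ref{local} can be iterated with a fixed time step, which produces a global suitable solution.
\end{proof}

\section{Optimality of the exponent}
\begin{proof}[Proof of Theorem \ref{opt}]
Let $\Pi$ be a bounded, compactly supported function with the same five moments as $M^{\lambda_1}$. For small $c$ and $\eps$, the datum $F_0=M+c\eps(M^{\lambda_1}-\Pi)$ satisfies \eqref{data}. We use only the second bound in \eqref{final}, for one fixed choice of the parameters. Recall that $m\le k_1\le1/4$.

Let $E_*$ be large, and let $G_*$ be the function $G$ of \eqref{G} at energy $E_*$. Let $\chi_1$ be a cutoff supported in $[-1,1]$ with $\chi_1(0)=1$. Consider the invariant
\[
\Upsilon=\chi_1(E-E_*)\,\chi_1\big(|\ell|^2-\max G_*\big).
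\]
It equals $1$ on the circular orbits of energy $E_*$. Its derivatives of order at most two are bounded by a power of $E_*$. On its support $G_*(u)\ge\max G_*-1-2u$. By \eqref{G}, $u$ is therefore asymptotic to the maximum point of $G_*$, where $V=aE_*+O(1)$. So on this support
\[
\rho=e^{-(a+o(1))E_*},\qquad M=e^{-(1+o(1))E_*}.
\]
For each fixed $N\ge2$, all Lebesgue norms of $\Upsilon^N$ are of size $e^{o(1)E_*}$.

Fix $\delta\in(0,a)$ and an integer $N\ge\max(2,12/\delta)$, and put $I(t)=\int F(t)\Upsilon^N$. By convexity, $Q_F^*\Upsilon^N\ge N\Upsilon^{N-1}Q_F^*\Upsilon$. H\"older's inequality, conservation of mass, \eqref{dual} and \eqref{final} give
\[
\frac d{dt}I^{1/N}\ge-C\sup_{\operatorname{supp}\Upsilon}|Q_F^*\Upsilon|\ge-e^{o(1)E_*}\Big(e^{-aE_*}+(1+t)^{-k_1}e^{-(1-m)aE_*}\Big).
\]
Take $t=e^{(a-\delta)E_*}$. Since $m\le k_1$, for large $E_*$ the total decrease of $I^{1/N}$ on $[0,t]$ is at most $e^{-\delta E_*/3}$. On the other hand, $I(0)^{1/N}\ge e^{-2E_*/N}\ge e^{-\delta E_*/6}$. Hence $I(t)\ge(1-o(1))I(0)$.

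Because $M\le M^{\lambda_1}$, we have $I(0)\ls\eps^{-1}\int g(0)\Upsilon^N$. Therefore, for large $E_*$,
\[
\int g(t)\Upsilon^N\ge\tfrac12\int g(0)\Upsilon^N\ge e^{-(\lambda_1+o(1))E_*}.
\]
By H\"older's inequality,
\[
\|M^{-\lambda_2}g(t)\|_{L^{\mathsf q}}\ge e^{-(\lambda_1-\lambda_2+o(1))E_*}=t^{-(\lambda_1-\lambda_2)/(a-\delta)+o(1)}.
\]
Every large $t$ is of this form, and $\delta$ is arbitrary.
\end{proof}

\end{document}
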